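\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}\newcommand{\cM}{\mathcal M}\newcommand{\fX}{\mathfrak X}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fd}{\mathfrak d}
\newcommand{\BM}{\mathrm{BM}}\newcommand{\lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\Sel}{Sel}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
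\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Locality of Hecke eigenspaces in the completed cohomology of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a locality theorem for the $p$-adic Banach representations of $\GL_n(L)$ in the completed cohomology of definite unitary groups, for every $n$ and every finite extension $L$ of $\Q_p$ with $p>16n^2$. Under genericity hypotheses, two Hecke eigenspaces with locally algebraic vectors are isomorphic up to multiplicity if their Galois representations have the same, residually irreducible, restriction to $\Gal(\bar L/L)$. The two global representations need not be congruent. The proof places both eigenspaces on the boundary of a Shimura variety of signature $(2n,n)$, and recovers the boundary as local cohomology of the middle degree homology.
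\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Statement of main results}
Let $L$ be a finite extension of $\Q_p$ and let $n\ge2$. A global Galois representation $r$ occurring in the completed cohomology of a unitary group cuts out an admissible unitary Banach representation $\Pi(r)$ of $\GL_n(L)$. The $p$-adic local Langlands program rests on the expectation that, up to multiplicity, $\Pi(r)$ depends only on $r|_{\Gal_L}$; see \cite[\S6]{CEG}. For $\GL_2(\Q_p)$ this is Emerton's local-global compatibility theorem \cite{Eme11}.

For other groups, the results in the literature concern parts of $\Pi(r)$. Building on \cite{PanII}, Qiu and Su \cite{QS} show for $\GL_2(L)$ that the locally $\sigma$-analytic vectors are local when $r$ is classical. For $\GL_n$, certain subrepresentations built from principal series are local \cite{BH,Din}. Modulo $p$ we refer to \cite{DL,BHH}. In this paper we treat the whole Banach representation, in any rank.

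We fix some notation. Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits, with $F/F^+$ unramified at all finite places. Let $\tilde F$ be its Galois closure. Let $\mathsf G_0$ be the unitary group of a totally definite hermitian space of dimension $n$, quasi-split at all finite places. Write the set of $p$-adic places of $F^+$ as $S_p=S_0\sqcup S_1$, where $F_u^+=\Q_p$ for $u\in S_1$. Put
\[m=[F^+:\Q],\qquad m_1=|S_1|,\qquad m_0=m-m_1 .\]
Fix $v\in S_0$, and let $L=F_v^+$ and $d=[L:\Q_p]$. Let $S\supset S_p$ be a finite set of split places. Let $U$ be a tame level which is a principal congruence subgroup at $S\setminus S_p$ and hyperspecial elsewhere. For $u\in S_0\setminus\{v\}$ fix a finite-dimensional locally algebraic representation $\sigma_u$ of $\SL_n(\cO_{F_u^+})$. Set
\[\tilde H(U)=\Hom\Big(\bigotimes_{u\in S_0\setminus\{v\}}\sigma_u,\ \Ord_{S_1}\mathcal C\big(\mathsf G_0(F^+)\backslash \mathsf G_0(\mathbb A^\infty_{F^+})/U,E\big)\Big),\]
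where $\Ord_{S_1}$ is the ordinary part for the Borel subgroups at $S_1$.

Let $r:\Gal_F\to\GL_n(E)$ be unramified outside $S$, with $r^c\cong r^\vee(1-n)$, and equipped with a full invariant flag at each $u\in S_1$. Let $\Pi(r)\subset\tilde H(U)$ be the corresponding eigenspace for the Hecke operators and the tori at $S_1$. We call $r$ \emph{generic} if:
\begin{enumerate}[(a)]
\item $\bar r(\Gal_{\tilde F(\zeta_p)})$ contains $\SL_n(\F_p)$;
\item $\bar r|_{\Gal_u}$ is absolutely irreducible for $u\in S_0$;
\item for $u\in S_1$, no two of the $n$ characters of $\bar r|_{\Gal_u}$ have ratio $1$ or $\bar\epsilon$;
\item $\Hom_{\Gal_q}(r,r(1))=0$ for $q\in S\setminus S_p$.
\end{enumerate}

\begin{theorem}\label{main}
There is a constant $C(n)$ with the following property. Assume $p>16n^2$ and $m_1\ge C(n)m_0$. Let $r,r'$ be generic, and suppose that
\begin{enumerate}[(1)]
\item $\Pi(r)\ne0$, and $\Pi(r')$ has nonzero locally algebraic vectors;
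\item either $\bar r\cong\bar r'$ compatibly with the flags, or $(\bar r\times\bar r')(\Gal_{\tilde F(\zeta_p)})$ contains $\SL_n(\F_p)^2$;
\item there is a prime $\ell$, prime to $S$ and completely split in $F$, such that at each place above $\ell$ no ratio of Frobenius eigenvalues of $\bar r\oplus\bar r'$ equals $\ell$.
\end{enumerate}
If $r|_{\Gal_L}\cong r'|_{\Gal_L}$, then there are integers $a,a'\ge1$ and an isomorphism of Banach representations of $\GL_n(L)$
\[\Pi(r)^{\oplus a}\cong\Pi(r')^{\oplus a'}.\]
\end{theorem}

There is no condition on the ramification of $L$, on the Hodge--Tate weights, or on the inertial type. The representations $r,r'$ need not be classical at $S_1$. They move in Hida families of dimension at least $nm_1$, which is much larger than the dimension of the local deformation space. So the condition $r|_{\Gal_L}\cong r'|_{\Gal_L}$ holds along families of positive dimension.

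The theorem is not the full locality conjecture. We do not treat local representations which are not de Rham or are residually reducible, we do not compare different fields $F$, and we use the ordinary places $S_1$ in an essential way.

\subsection{Overview of the proof of main results}
Choose a finite order character $\psi$ which is trivial on $\Gal_L$, and put
\[t=r'\psi,\qquad t'=r'\psi^{-c},\qquad s=t\oplus r\oplus t'.\]
Up to a Tate twist, $s$ occurs on the boundary of a Shimura variety whose minimal Levi subgroup is $\GL_{n/F}\times\mathsf G_0$. At $v$ we take ordinary parts for the parabolic of type $(n,n,n)$, and we let $\GL_n(L)$ act through the first block.

Since $t$ and $r$ agree on $\Gal_L$, the possible filtrations of $s|_{\Gal_L}$ form a projective line. The torus $\mathbb G_m\subset\operatorname{Aut}(s)$ has two fixed points on this line. At one of them the boundary contributes $\Pi(r)$. At the other it contributes a representation $\Theta$ which comes from $\GL_{n/F}$ and does not depend on $r$. We show that these agree up to multiplicity, in three steps.
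\begin{itemize}
\item For suitable $\psi$ the patched deformation stack is smooth at $s$. It has coordinates $b$ of positive weight and $c$ of negative weight. Let $\beta$ and $-\gamma$ be the sums of their weights.
\item The Galois action on the middle degree homology, together with $p$-adic local Langlands for $\GL_2(\Q_p)$ at $S_1$, produces $\beta+\gamma+1$ consecutive graded pieces of one graded module. The inner $\beta+\gamma-1$ pieces receive nothing from the boundary, so they have large depth. This is the largest number for which that is possible.
\item This extremality identifies the boundary with the restriction of the module to the fixed locus. A blow-up then compares the two components of the fixed locus.
\end{itemize}

The use of the boundary to reach $\GL_{n/F}$ follows \cite{Sch15,NT,ACC,CN}. The description of cohomology at a reducible point by covariants is predicted by the conjectures in \cite[\S9]{EGH}; see \cite{JNW} for modular curves. Our commutative algebra is a converse to the computation of local cohomology of covariants \cite{VdB}, and uses the idea of windows \cite{HL15}. The choice of $\psi$ adapts a method of Mazur and Rubin \cite{MR}. The depth estimates follow \cite{CG,GN}.

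\subsection{Applications to the $p$-adic local Langlands program}
Let $r,r'$ be as in Theorem \ref{main}, with the same restriction to $\Gal_L$. The following are immediate consequences.

\begin{corollary}
Up to multiplicity, $\Pi(r)$ and $\Pi(r')$ have the same locally $\Q_p$-analytic vectors, and the same locally $J$-analytic vectors for every set $J$ of embeddings of $L$. The reductions of their unit balls have the same irreducible subquotients.
\end{corollary}

Let $\pi$ be an irreducible locally algebraic subrepresentation of $\Pi(r')$. Put $\|w\|_r=\max_i\|f_i(w)\|$ for $w\in\pi$, where $(f_i)$ is a basis of $\Hom_{\GL_n(L)}(\pi,\Pi(r))$.

\begin{corollary}
The representation $\pi$ embeds in $\Pi(r)$, and the invariant norms $\|\cdot\|_r$ and $\|\cdot\|_{r'}$ on $\pi$ are equivalent.
\end{corollary}

\subsubsection*{Organization of the paper}
\S\ref{sec:alg} contains the commutative algebra. In \S\ref{sec:gal} we choose $\psi$ and describe the deformations of $s$. In \S\ref{sec:sh} we study the patched homology of the Shimura variety. Theorem \ref{main} is proved in \S\ref{sec:proof}.

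\subsubsection*{Notations and conventions}
The coefficient field $E/\Q_p$ is finite and is enlarged when necessary. It has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. The cyclotomic character is $\epsilon$. For a split place $u$ of $F^+$ we fix $\tilde u|u$ in $F$, and write $\Gal_u$ for a decomposition group at $\tilde u$. We put $\nu=d\binom n2$.

Implied constants in $O(\cdot)$ depend only on $n$. The constant $C(n)$ is chosen so that the finitely many inequalities ``$m_1$ exceeds $O(m_0)$'' used below hold.

Complexes are cohomologically graded. The degrees of a graded module are called \emph{weights}. For a sequence $b$ of length $j$, the Koszul complex $K_b$ sits in degrees $[-j,0]$. We say that $M$ has \emph{depth $\ge j$ along} a closed set $Z$ if $H_Z^i(M)=0$ for $i<j$. We often use the following fact: a complex in $D^{\le0}$ which is a module outside $Z$ and has depth $\ge2$ along $Z$ is a module, equal to the direct image of its restriction to the complement of $Z$.

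\section{Graded modules with many pieces of large depth}\label{sec:alg}
In this section modules need not be finitely generated. All isomorphisms in the statements are functorial.

\subsection{A purity lemma}\label{ss:pure}
Let $B$ be a Noetherian $\Z$-graded ring. Let $b=(b_1,\dots,b_{h_+})$ and $c=(c_1,\dots,c_{h_-})$ be homogeneous elements with weights in $\{1,2\}$ and $\{-1,-2\}$ respectively, where $h_\pm\ge2$. Assume that $b$, $c$ and $(b,c)$ are Koszul regular, and that
\[B/(c)=A[b],\qquad B/(b)=A[c],\]
where $A=B/(b,c)$ has weight $0$. Put $h=h_++h_-$, and let $\beta$ and $-\gamma$ be the sums of the weights of $b$ and of $c$.

The preimage in $\Spec B$ of $\cE=\Spec A\subset\Spec B_0$ is $V(b)\cup V(c)$. Let $\mathcal U$ be its complement.

\begin{lemma}\label{pure}
Let $M$ be a graded module with $M=\Gamma(\mathcal U,\tilde M)$. Suppose that $M_w$ has depth $\ge h-1$ along $\cE$ for $-\beta<w<\gamma$. Put $W=(M/(b,c)M)_0$. Then:
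\begin{enumerate}[(i)]
\item $M\lotimes_BB/(c)=W\otimes_AA[b]$.
\item For $i<h-1$, the group $H^i_\cE(M_{-\beta})$ is $W$ if $i=h_+$ and is zero otherwise. The group $H^i_\cE(M_\gamma)$ is $W$ if $i=h_-$ and is zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=\{w:-\beta<w<\gamma\}$. For $w\in J$, the complex $R\Gamma(\mathcal U,\tilde M)_w$ has cohomology $M_w$ in degree $0$ and none in degrees $1,\dots,h-3$. Moreover $K_b\otimes R\Gamma(\mathcal U,\tilde M)=0$. If $0<w<\gamma$, then $(K_b\otimes M)_w$ involves only weights in $J$, so its cohomology lies in degrees $\ge h-1-h_+\ge1$. It also lies in degrees $\le0$. With the symmetric statement for $c$, we get
\begin{equation}\label{kos}
(K_b\otimes M)_w\simeq0\quad(0<w<\gamma),\qquad (K_c\otimes M)_w\simeq0\quad(-\beta<w<0).
\end{equation}

Choose a complex $P$ in degrees $\le0$ of free graded modules generated in weights in $J$, with a map $P\to M$ which is a quasi-isomorphism in all weights in $J$. The complex $P/b$ is zero in weights $\ge\gamma$. By \eqref{kos} it is acyclic in all weights $>0$. Likewise $P/c$ is acyclic in all weights $<0$. Hence $P/(b,c)\simeq K_c\otimes P/b\simeq K_b\otimes P/c$ is acyclic outside weight $0$. Its weight $0$ part $W'$ is quasi-isomorphic to $(P/b)_0$ and to $(P/c)_0$. By induction on the weight,
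\begin{equation}\label{Pc}
P/c\simeq W'\lotimes_AA[b],\qquad P/b\simeq W'\lotimes_AA[c].
\end{equation}
The complex $W'\simeq(K_c\otimes P)_0$ is bounded. Indeed, it is built from the $P_w$ with $0\le w\le\gamma$, and $P_\gamma$ is bounded because $(K_b\otimes P)_\gamma\simeq0$.

The complex $R\Gamma_{(b)}P=P\otimes H^{h_+}_{(b)}(B)[-h_+]$ has an exhaustive increasing filtration by copies of $(P/b)[-h_+]$. Their weights are lowered by at least $\beta$, and exactly one copy is lowered by $\beta$. So $R\Gamma_{(b)}P$ lives in weights $\le-\beta$, and equals $W'[-h_+]$ in weight $-\beta$. The same holds symmetrically for $c$. Also $R\Gamma_{(b,c)}P$ is filtered by copies of $W'[-h]$, some of which have weight $0$. Consider the Mayer--Vietoris triangle
\[R\Gamma_{(b,c)}P\to R\Gamma_{(b)}P\oplus R\Gamma_{(c)}P\to R\Gamma_\cE P .\]
In weight $0$ it shows that $R\Gamma_\cE(M_0)$ has an exhaustive increasing filtration by copies of $W'[1-h]$. The lowest cohomology group of $W'$ survives in such a filtration. The hypothesis on $M_0$ therefore forces $W'$ to be a module.

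The triangle now shows that $P$ has depth $\ge2$ along $\cE$. The map $P\to M$ is a quasi-isomorphism on $\mathcal U$, since $J$ contains two consecutive integers. Hence $P\simeq M$ and $W'=W$. Then (i) is \eqref{Pc}, and (ii) is the triangle in weights $-\beta$ and $\gamma$.
\end{proof}

\subsection{Comparison of two fixed loci}\label{ss:swap}
We keep $B,b,c,A,\cE,\mathcal U$, and assume that $B$ and $A$ are regular and $B_0$ is local. Let $k\ge2$, and suppose that $b_1,\dots,b_k$ have weight $1$ and $c_1,\dots,c_k$ have weight $-1$. Write $b^\circ,c^\circ$ for the remaining elements. Let $a_i,a_i'\in B_0$ for $1\le i\le k$, such that the $a_i-a_i'$ are part of a regular system of parameters of $A$. They generate an ideal $\fd\subset A$, and we put $\cD=V(\fd)\subset\cE$.

Let $\fX\subset\Spec B\times\mathbb P^1$ be the scheme of common eigenlines of the matrices
\[\mathsf X_i=\begin{pmatrix}a_i&b_i\\c_i&a_i'\end{pmatrix},\qquad 1\le i\le k,\]
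and let $\lambda_i$ be the eigenvalue of $\mathsf X_i$ on the line. In the chart where the line is spanned by $(1,z)$, the function $z$ has weight $-1$ and the equations are
\begin{equation}\label{chart}
c_i=zy_i,\qquad\text{where }y_i=\lambda_i-a_i'=a_i-a_i'+zb_i .
\end{equation}
This chart is a ring as in \S\ref{ss:pure}, for the sequences $b$ and $(z,c^\circ)$. \emph{From now on $h_\pm,h,\beta,\gamma$ refer to this chart}, and we assume $h_\pm>k$. The other chart has sequences $(z^{-1},b^\circ)$ and $c$, with the same values of $h$ and $\beta+\gamma$. The fixed locus of $\fX$ consists of two copies of $\cE$: the copy $\cE_1$ where $z=0$ and $\lambda=a$, and the copy $\cE_2$ where $z=\infty$ and $\lambda=a'$.

Let $B'=B[\lambda_1,\dots,\lambda_k]/(\det(\mathsf X_i-\lambda_i))_i$. The map $\fX\to\Spec B'$ is a closed immersion over the open set where some $\mathsf X_i-\lambda_i$ is nonzero.

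Let $\cW$ be a $\mathbb G_m$-equivariant quasi-coherent sheaf on $\fX$ which is the direct image of its restriction to the preimage of $\mathcal U$. Put $M=\Gamma(\fX,\cW)$, a graded $B'$-module.

\begin{proposition}\label{swap}
Let $w_+-w_-=\beta+\gamma$. Suppose that a Noetherian $B_0$-algebra $\mathcal R$, not necessarily commutative, acts on $\cW$. Suppose that for $w_-<w<w_+$ the module $M_w$ is finitely generated over $\mathcal R$, has depth $\ge h-1$ along $\cE$, and has depth $\ge h+1$ along $\cD$. Then there are $A$-modules $W_1,W_2$ of depth $\ge2$ along $\cD$ such that:
\begin{enumerate}[(i)]
\item Away from $\cD$, and with $W_j$ placed on $\cE_j$,
\[\bigoplus_{i<h-1}H^i_\cE(M_{w_-}\oplus M_{w_+})\cong W_1^{\oplus2}\oplus W_2^{\oplus2}.\]
\item $W_1/\fd W_1\cong W_2/\fd W_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1.} The open set $\lambda_i\ne a_i'$ of $\fX$ lies in the chart \eqref{chart}. So Lemma \ref{pure} applies to $M[1/y_i]$, after a shift of weights. The resulting modules $W$ glue to a sheaf on $\cE_1\setminus\cD$, and we let $W_1$ be its module of sections. The other chart gives $W_2$. Lemma \ref{pure}(ii) gives (i).

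\emph{Step 2. On $\{b\ne0\}$ the sheaf $\tilde M$ is coherent over $\mathcal R[b]$ and has depth $\ge h_-+2$ along $\cD$.} Let $J=\{w:w_-<w<w_+\}$. View $M$ as a module over the polynomial ring $B_0[b]$. Choose $P\to M$ as in the proof of Lemma \ref{pure}, but free over $B_0[b]$. The proof of \eqref{kos} still applies to $b$, and shows that $P/b$ is acyclic in weights $>w_-+\beta$.

For $w\le w_-+\beta$, the last term of $K_b$ does not contribute to $(K_b\otimes P)_w$. So $(P/b)_w$ is built from the $M_{w'}[i]$ with $w'\in J$ and $0\le i<h_+$. The complex $P$ has a finite filtration with graded pieces $(P/b)_w\otimes_{B_0}B_0[b]$. Hence $P$ has finitely generated cohomology over $\mathcal R[b]$. It has depth $\ge h_-$ along $\cE$ and depth $\ge h_-+2$ along $\cD$.

If $f\in B_0$ vanishes on $\cE$, then $K_b\otimes M[1/f]$ is acyclic. By induction on the weight, $P[1/f]\to M[1/f]$ is a quasi-isomorphism in all weights $>w_-$. So $P\to M$ is a quasi-isomorphism on $\{b\ne0\}$ away from $\cE$. By the depth along $\cE$, it is a quasi-isomorphism on all of $\{b\neq0\}$. This proves the claim.

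\emph{Step 3.} We work on the open set $(b_1,\dots,b_k)\ne0$ of $\fX$. It lies in the chart \eqref{chart}, and $\cW=\tilde M$ there. Consider the closed subschemes
\[Y_1=\{z=0,\ c^\circ=0\},\qquad Y_2=\{y=0,\ c^\circ=0,\ b^\circ=0\}.\]
The first is open in $\Spec A[b]$ and is cut out by $h_-$ equations. By Step 2, $\cW\lotimes\cO_{Y_1}$ has depth $\ge2$ along $\cD$. Away from $\cD$ it is $W_1\otimes_A\cO_{Y_1}$ by Lemma \ref{pure}(i), after a shift of weights which we fix from now on. Therefore
\begin{equation}\label{Y1}
\cW\lotimes\cO_{Y_1}=W_1\otimes_A\cO_{Y_1}.
\end{equation}

The scheme $Y_2$ is open in the spectrum of $A[b_1,\dots,b_k,z]/(a_i'-a_i-zb_i)_i$, the extended Rees algebra of $\fd$. So $Y_2/\mathbb G_m$ is the blow-up $\pi:Y\to\Spec A$ along $\cD$, with exceptional divisor $Y_0=(Y_1\cap Y_2)/\mathbb G_m$. Let $\mathcal Q$ be the derived restriction of $\cW$ to $Y$. By \eqref{Y1}, its derived restriction to $Y_0=\mathbb P^{k-1}_\cD$ is the pullback of $W_1\lotimes_AA/\fd$. On $\{z\ne0\}$ the equations $y=c^\circ=0$ are equivalent to $c=0$. So Lemma \ref{pure}(i) for the other chart shows that $\mathcal Q=W_2$ on $Y\setminus Y_0$.

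By Orlov's decomposition of the derived category of a blow-up \cite{Orl,BS}, a complex whose restriction to $Y_0$ is pulled back from $\cD$ is pulled back from $\Spec A$. Thus $\mathcal Q=L\pi^*Q_0$ with $Q_0=R\pi_*\mathcal Q$, and
\[Q_0\lotimes_AA/\fd\cong W_1\lotimes_AA/\fd,\qquad Q_0=W_2\ \text{ away from }\cD .\]
The first isomorphism shows that $Q_0$ has depth $\ge2$ along $\cD$, since depth is computed by the Koszul complex.

By Step 2, $Q_0$ has finitely generated cohomology over $\mathcal R$. If its top cohomology were in positive degree, it would be killed by a power of $\fd$ and would vanish modulo $\fd$, so it would be zero. Hence $Q_0\in D^{\le0}$, and so $Q_0=W_2$. Taking $H^0$ in the first isomorphism gives (ii).
\end{proof}

\section{An Eisenstein point and its deformations}\label{sec:gal}
From now on $r,r'$ are as in Theorem \ref{main}, with common restriction $\rho$ to $\Gal_L$. \emph{All auxiliary data are chosen to work both for the pair $(r,r')$ and for the pair $(r',r')$.}

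\subsection{The auxiliary character}
\begin{lemma}\label{good}
Let $j\ge1$. The set of $g\in\Gal_F$ such that no ratio of eigenvalues of $(r\oplus r')(g)$ lies in $\epsilon(g)\mu_j$ is open and has full measure.
\end{lemma}
\begin{proof}
By (a) and \cite{Man}, the Zariski closures of the images of $r$ and $r'$ contain $\SL_n$. Suppose that the condition fails on a whole component of the closure of the image of $(r,r',\epsilon)$. Then, on a maximal torus, $\epsilon$ is a ratio of two weights of $r\oplus r'$. Averaging over the Weyl group shows that $\epsilon^n$ equals $1$ or $(\det r/\det r')^{\pm1}$ on an open subgroup. This is impossible, as $\det r=\det r'$ on $\Gal_L$.
\end{proof}

Choose distinct primes $\ell_1,\ell_2$, larger than $6n^2$ and than the orders of the images of $\bar r$, $\bar r'$ and $\bar\epsilon$. Call a split prime of $F^+$ \emph{good} if it is prime to $S$ and $\ell$ and its Frobenius satisfies Lemma \ref{good} with $j=p\ell_1\ell_2$. By the Grunwald--Wang theorem there is a character $\psi_0$ of $\Gal_F$, of order dividing $\ell_1\ell_2$, such that:
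\begin{itemize}
\item it is trivial at $\tilde v$ and above $\ell$;
\item it is unramified of order $\ell_1$ at $\tilde u$ for $u\in S\setminus\{v\}$, and unramified of order $\ell_2$ at $\tilde u^c$ for $u\in S$;
\item it is ramified only above good primes, and at exactly one place above some rational prime $q_0$ which splits completely in $F$.
\end{itemize}
We will take $\psi=\psi_0\chi$, where $\chi$ is a character of $\Gal_{F^+}$ of order dividing $p$. It will be ramified only at good primes, and trivial at $S$, above $\ell q_0$, and below the ramified places of $\psi_0$. Let $S'$ be the union of $S$ and the primes where $\psi$ ramifies.

Put $t=r'\psi$, $t'=r'\psi^{-c}$ and $s=t\oplus r\oplus t'$. Then $s$ extends to an odd representation $\Gal_{F^+}\to\mathcal G_{3n}(E)$ as in \cite{CHT}, in which $t$ and $t'$ are isotropic and dual to each other. Its centralizer is $\mathbb G_m\times\mu_2$, where $\mathbb G_m$ acts on $t,r,t'$ with weights $1,0,-1$. Accordingly $\ad s=\bigoplus_{|j|\le2}\ad_j$. By construction $H^2(\Gal_q,\ad s)=0$ for all $q\in S'$.

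Multiplying an inertia element above $q_0$ by its complex conjugate, we get an element $\tau$ which acts on $t,r,t'$ by scalars $\zeta,1,\zeta^{-1}$. Here $\zeta$ has order prime to $p$ and greater than $6n^2$.

\subsection{Vanishing of dual Selmer groups}
For $u|p$ we define a filtration of $s|_{\Gal_u}$, with stabilizer $\fq_u\subset\mathfrak{gl}_{3n}$. For $u\in S_0$ its graded pieces are $t,r,t'$, in this order.

Divide $S_1$ into two sets $S_1^\pm$ whose sizes differ by at most one. For $u\in S_1$, let $t_i,r_i,t_i'$ be the $i$-th characters of the given flags. The graded pieces are
\begin{align*}
&t_1\oplus r_1,\ t_1',\ \dots,\ t_n\oplus r_n,\ t_n'&&(u\in S_1^+),\\
&t_1',\ t_1\oplus r_1,\ \dots,\ t_n',\ t_n\oplus r_n&&(u\in S_1^-).
\end{align*}

Let $c_\infty$ be a complex conjugation. We have $\dim\ad_{\pm1}^{c_\infty=1}=n^2$ and $\dim\ad_{\pm2}^{c_\infty=1}=\binom n2$. Counting roots gives, for $u\in S_1^\pm$ and $j\ne0$,
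\begin{equation}\label{euler}
\dim(\fq_u\cap\ad_j)-\dim\ad_j^{c_\infty=1}=\begin{cases}n&\text{if }\pm j>0,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{selmer}
One can choose $\chi$ so that the following holds for $j\ne0$. A class in $H^1(\Gal_{F^+,S'},\ad_j^\vee(1))$ is zero if it is trivial at $S'\setminus S_p$ and orthogonal to $H^1(\Gal_u,\fq_u\cap\ad_j)$ for all $u\in S_1$.
\end{proposition}
\begin{proof}
By hypothesis (2), the reduction $\overline{\ad}_j$ is either absolutely irreducible, or the sum of a scalar part and a trace zero part which are absolutely irreducible. This decomposition is compatible with $\fq_u$. In the second case the number $n$ in \eqref{euler} splits as $1+(n-1)$.

Let $Y$ be one of these constituents. Define $\Sel(Y)$ by the zero condition at $S_0$, the condition $H^1(\Gal_u,\bar\fq_u\cap Y)$ at $S_1$, and the unramified condition elsewhere. Let $\Sel^*(Y)$ be the dual Selmer group. The Greenberg--Wiles formula gives
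\begin{equation}\label{GW}
\dim\Sel(Y)-\dim\Sel^*(Y)\ge m_1/2-O(m_0)\ge\dim Y .
\end{equation}

We construct $\chi=\prod\chi_i$ inductively, with $\chi_i$ ramified at a single prime $q_i$. At each step we replace the condition at $q_i$, for every $Y$, by $\chi_i\otimes Y$, where $\chi_i$ is viewed as an additive character. This preserves \eqref{GW}.

Suppose that some $\Sel^*(Y_0)$ contains a class $\xi\ne0$. Let $T$ consist of $S$, the places above $\ell q_0$, the places below the conductor of $\psi_0$, and the $q_i$ already chosen. By class field theory there is a Kummer extension of $F^+(\zeta_p)$ of exponent $p$ with the following property: if $q$ splits completely in it, then $F^+$ has a character of order $p$ which is ramified exactly at $q$ and trivial at $T$. Let $K$ be its compositum with the fields cut out by $\psi_0$, $\psi_0^c$, the previous $\chi_i$, and $r,r',\epsilon$ modulo $p^2$.

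A power of $\tau$ is central in $\Gal(K/F^+)$ and acts on $Y$ and $Y^\vee(1)$ by nontrivial scalars. So their $H^1$ over this group vanishes. As $Y$ is absolutely irreducible, the image of the evaluation map $\Gal_K\to\Hom(\Sel(Y),Y)$ spans the target. Also $\xi|_{\Gal_K}\ne0$.

Take the product of one maximal minor for each $Y$ and of a nonzero coordinate of $\xi$. This is a nonzero polynomial of degree at most $12n^2+1<p$ on an $\F_p$-vector space quotient of $\Gal_K$. So it has a nonzero value. Hence there is a good prime $q$, completely split in $K$, such that every $\Sel(Y)$ surjects onto $H^1_{\rm ur}(\Gal_q,Y)$ and $\xi$ is nonzero at $q$.

By Poitou--Tate duality, relaxing the condition at $q$ does not enlarge $\Sel^*(Y)$. The new condition at $q$ meets the unramified one trivially. So each new $\Sel^*(Y)$ is the kernel of localization at $q$ on the old one. After finitely many steps all these groups vanish.

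A nonzero class as in the statement has a primitive integral multiple. We claim that its reduction lies in $\bigoplus_Y\Sel^*(Y)=0$, which is a contradiction. At $S_1$ this follows from (c) and the choice of $\psi_0$. At $S\setminus S_p$ the local cohomology vanishes. At the primes of $\psi_0$ a torsion class is unramified.

At $q_i$, let $\iota$ generate tame inertia and let $\phi$ be a Frobenius with $\chi(\phi)=1$. A cocycle $f$ satisfies $(\phi-1)f(\iota)=(\iota-1)f(\phi)$. Here $\phi\equiv1\bmod p^2$, and $\iota$ acts by a primitive $p$-th root of unity. So $f(\phi)\equiv0\bmod\varpi$, which is the required condition.
\end{proof}

\subsection{The local model}
For each $N\ge1$ choose a set $Q_N$ of split Taylor--Wiles primes of level $N$, of cardinality $|Q|$ independent of $N$, such that $H^1(\Gal_{F^+,S'},\overline{\ad}_0^\vee(1))$ injects into the local cohomology at $Q_N$. This is possible by (a); see \cite[\S2.5]{CHT} and \cite[\S6.2]{ACC}. Multiplying the Frobenius elements by powers of $\tau$, we arrange that $\bar s$ has $3n$ distinct eigenvalues at them. Then adding $Q_N$ does not change the cohomology of $\ad_j$ for $j\ne0$.

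Let $\Gamma_N$ be the largest quotient of $\Gal_{F^+,S'\cup Q_N}$ in which $\ker\bar s$ becomes pro-$p$. These groups have a bounded number of generators. We mark generators, fix a non-principal ultrafilter, and let $\Gamma$ be the limit of the marked profinite groups $\Gamma_N$.

Let $R$ be the deformation ring of the determinant \cite{Che} of $\bar s$ on the index two subgroup of $\Gamma$. It is Noetherian. Let $\fp\subset R$ be the prime defined by $s$, and let $\hat R$ be the completed local ring at $\fp$. We use the letters $s,t,r,t'$ also for deformations. Let $\cE\subset\Spec R$ be the closed set of sums $t\oplus r\oplus t'$ with $r$ polarized and $t'=t^{c\vee}(1-n)$. Let $\cD\subset\cE$ be the closed subset where $t|_{\Gal_L}\cong r|_{\Gal_L}$.

Fix a locally algebraic representation $\sigma_v$ of $\SL_n(\cO_L)$ occurring in $\Pi(r')$. For $u\in S_0$, consider the deformation space of a graded piece of $\bar s|_{\Gal_u}$. Let $Z$ be the closure of the twists of the potentially semistable deformations whose weights and inertial types are those allowed by $\sigma_u$. It has relative dimension $[F_u^+:\Q_p](\binom n2+1)+1$ by \cite{Kis}.

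The \emph{first block} is the first graded piece at $v$. The \emph{type conditions} require that all other graded pieces at $S_0$ lie in $Z$. Put
\[e=3n|Q|+2nm_1+3m_0-d .\]
Consider the locus in $\cE$ where the representations are triangular at $S_1$, the type conditions hold, and the first block lies in a given set of dimension $\nu+1+j$. In either fibre over $\Spec\cO$, it has dimension at most
\begin{equation}\label{dimE}
e+j+nm_1-nm+1 .
\end{equation}
This is the usual Taylor--Wiles count. The patched rings of $r$ and $t$ are quotients of power series rings over the local lifting rings. With all weights fixed, $r$ contributes $n|Q|$ and $t$ contributes $2n|Q|-(nm-1)$. There are $3nm_1+3m_0-d+j$ further variables.

\begin{proposition}\label{model}
Consider the stack over $\Spec\hat R$ of polarized representations of $\Gamma$, with filtrations at all $u|p$ whose graded pieces deform those of $s$. It is $[\fX/(\mathbb G_m\times\mu_2)]$, with $\fX$ as in \S\ref{ss:swap}, and with $\mu_2$ acting trivially. The sets $\cE$ and $\cD$ pull back to those of \S\ref{ss:swap}, and
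\[k=dn^2+1,\qquad h=n(m+m_1),\qquad\beta+\gamma=2nm+nm_1,\qquad h_\pm=nm_1+O(m_0).\]
The first block is $t$ on $\cE_1$ and $r$ on $\cE_2$. The map from $\fX$ to the deformation spaces of the graded pieces at $S_0$ is formally smooth.
\end{proposition}
\begin{proof}
First impose the filtrations only at $S_1$. All local lifting problems are then smooth at $s$. The standard presentation of the global lifting ring over the local ones \cite[\S4]{BG} passes to the limit $\Gamma$. It bounds from below, by an Euler characteristic, the dimension of the fibre of restriction to $S_0$.

The tangent space of this fibre is graded by $\mathbb G_m$. In weight $0$ its dimension is at most the corresponding Euler characteristic, by the choice of $Q_N$. In the other weights the same holds by Proposition \ref{selmer}. So the relations have independent differentials, and restriction to $S_0$ is formally smooth at $s$.

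The filtrations at $S_1$ and at $S_0\setminus\{v\}$ are unique when they exist, and so is the subrepresentation of rank $2n$ at $v$. Imposing all of them gives a smooth closed substack of the stack of representations. By \cite{WE} and Luna's slice theorem, it has the form $[\Spec B/(\mathbb G_m\times\mu_2)]$. The ring $B_0$ is a quotient of $\hat R$, since invariants are generated by traces. We take for $b,c$ the homogeneous coordinates of nonzero weight.

The representation $\rho$ is absolutely irreducible and $H^2(\Gal_L,\ad\rho)=0$. So the completion of $E[\Gal_L]$ at $\rho$ is a matrix algebra over noncommutative power series in $k=\dim H^1(\Gal_L,\ad\rho)=dn^2+1$ variables. A deformation of $\rho\oplus\rho$ is therefore a $k$-tuple of $2\times2$ matrices $\mathsf X_i$. By smoothness, their entries can be taken among the coordinates of $B$. A subrepresentation deforming $\rho$ is a common eigenline. This gives $\fX$, and the last assertion follows from \eqref{chart}.

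The numbers of coordinates are Euler characteristics. By \eqref{euler}, a place in $S_1^\pm$ contributes $2n$ to $h_\pm$ and $3n$ to $\beta+\gamma$. The set $S_0$ contributes $m_0(3n^2-2n^2-2\binom n2)=nm_0$ to $h$. It contributes $m_0(4n^2-2n^2-4\binom n2)=2nm_0$ to $\beta+\gamma$.
\end{proof}

Let $\fX_Z\subset\fX$ be defined by the type conditions. By \eqref{dimE} with $j=dn^2-\nu$, and since there are $h$ coordinates of nonzero weight,
\begin{equation}\label{dimX}
\dim[\fX_Z/\mathbb G_m]\le e+dn^2-\nu+2nm_1 .
\end{equation}

Let $\iota$ run over a CM type of $F$, and let $s^\iota$ be the corresponding conjugates of $s$. In the limit they are representations of the ultrapower $\Gamma^*$ of $\Gal_{\tilde F}$. Call a point \emph{big} if the Zariski closure of the image of $\prod_\iota s^\iota$ contains $\prod_\iota\SL_{3n}$. This is an open condition in characteristic zero \cite[\S4]{BGGT}.

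Let $X^\circ\subset\Spec B_0$ be the open set of big points at which the $\mathsf X_i$ do not all commute, and let $\fX^\circ\subset\fX$ be its preimage. Over $X^\circ$ the eigenline is unique and infinitesimally rigid. So $\fX^\circ/\mathbb G_m$ is a closed subscheme of $X^\circ$.

\begin{lemma}\label{codim}
The complement of $\fX^\circ$ in $\fX_Z$ has codimension at least $dn^2$.
\end{lemma}
\begin{proof}
In the chart \eqref{chart}, the $\mathsf X_i$ commute exactly when the vectors $(b_i)$ and $(y_i)$ are proportional. This has codimension $k-1=dn^2$, also after fixing the eigenvalues on the quotient line.

Let $Y$ be an irreducible constituent of $\ad_j$ with $j\ne0$. Because of $\tau$, its $H^1$ over the image of $s$ vanishes. The estimate \eqref{GW} holds in characteristic zero as well. So we can find $dn^2$ tuples, each of $6n^2$ elements $g\in\ker s$, such that the entries of nonzero weight of all the $\log s(g)$ are independent coordinates on the fibre of restriction to $S_0$.

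Choose Lie words which give a basis of $\mathfrak{pgl}_{3n}$ when evaluated on some basis of $\bigoplus_{j\ne0}\ad_j$. For each tuple, the determinant of these words in the $\log s(g)$ vanishes wherever the closure of the image of $s$ does not contain $\SL_{3n}$. Set the coordinates of weight $0$ to zero. The initial forms of these determinants are then nonzero polynomials in disjoint sets of variables. So their common zero locus has codimension at least $dn^2$.

Every point outside this locus is big. Otherwise, by Goursat's lemma, $\ad s^\iota$ and $\ad s^{\iota'}$ would have the same character for some $\iota\ne\iota'$, and this would persist at $\fp$. But a suitable inertia element above $q_0$ is non-scalar in $s^\iota$ and trivial in $s^{\iota'}$.
\end{proof}

\section{The unitary Shimura variety and its boundary}\label{sec:sh}
\subsection{Patched ordinary homology}
Add $n$ hyperbolic planes to the hermitian space of $\mathsf G_0$, and let $\mathsf G$ be the resulting unitary group. Its Shimura variety has dimension $D=2n^2m$. A minimal rational parabolic $\mathsf P$ has Levi subgroup $\GL_{n/F}\times\mathsf G_0$. We twist all Galois representations attached to $\mathsf G$ by $\epsilon^n$. Then a pair $(t,r)$ on the Levi subgroup, with $t$ suitably normalized, has parameter $t\oplus r\oplus t'$.

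At $S'\setminus S_p$ we take principal congruence level: the level of $U$ at $S$, and a level deeper than the conductor of $\psi$ at $S'\setminus S$, so that the level is neat. Let $U'\subset U$ be the induced level for $\mathsf G_0$. At $Q_N$ we take the usual Taylor--Wiles level with diamond operators. All homology is localized at $\bar s$ and at an ordering of the Frobenius eigenvalues at $Q_N$.

We use three known results. They are usually stated for unitary similitude groups, and pass to $\mathsf G$ through connected components.
\begin{enumerate}[(A)]
\item \emph{Vanishing} \cite{CS,HL,YZ}. By hypothesis (3), with $\F$-coefficients and at any level at $p$, we have $H_i=0$ for $i<D$ and $H_i^{\BM}=0$ for $i>D$.
\item \emph{The congruence relation} \cite{Wed,Wu}. Put $V=\bigotimes_\iota\wedge^ns^\iota$. After a twist of the Galois action by a character, and for the appropriate CM type, every $g\in\Gal_{\tilde F}$ satisfies the characteristic polynomial of $V(g)$ on a classical Hecke eigenspace.
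\item \emph{The boundary} \cite[\S3]{NT}, \cite{Pin}. The completed cohomology of a Borel--Serre stratum is a finite sum of parabolic inductions of completed cohomology of its Levi subgroup. On the contribution of the zero-dimensional strata of the minimal compactification, $\Gal_{\tilde F}$ acts through its abelianization.
\end{enumerate}

Only the stratum of $\mathsf P$ survives localization, and it lies over the zero-dimensional strata. Indeed, any other stratum has a Levi factor $\GL_{a/F}$ with $0<a<n$. By \cite{Sch15} it would give a semisimple representation of dimension $a$ whose characteristic polynomials divide those of $\bar s$. This representation factors through the image of $\bar s$, and is trivial on a diagonal copy of $\SL_n(\F_p)$. That is impossible, since $\SL_n(\F_p)$ has elements without the eigenvalue $1$. On the stratum of $\mathsf P$, the residual parameter of $\GL_{n/F}$ is $\bar t$ or $\bar t'$.

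Let $\mathsf Q\subset\prod_{u|p}\GL_{3n}(F_u^+)$ be the parabolic with the shapes $\fq_u$. Its Levi subgroup has three factors $\GL_n$ at each $u\in S_0$, and $n$ factors $\GL_2(\Q_p)\times\GL_1(\Q_p)$ at each $u\in S_1$. We write $\GL_n(L)$ for the first block.

Take the derived $\mathsf Q$-ordinary part \cite{Eme10} of the completed cohomology with coefficients in $E/\cO$. Localize at the central characters given by the determinants of the graded pieces of $\bar s$. Apply $\Hom_{\SL_n}(\sigma_u^\circ,-)$ on each block at $S_0$ other than the first, where $\sigma_u^\circ$ is a lattice. Finally take Pontryagin duals, and pass to the limit over $N$ along the ultrafilter as in \cite[\S9]{Sch18} and \cite{GN}. The minimal complexes have bounded rank because the eigenvalues at $Q_N$ are distinct \cite[\S6]{KT}. We obtain a triangle
\[\partial\to C\to C^{\BM},\]
normalized so that $H^j$ is homology of degree $D-j$.

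These complexes carry commuting actions of the Levi subgroup, of $\Gamma^*$, and of the ultraproduct $\mathbb T$ of the abstract Hecke algebras, which surjects onto $R$. They are perfect over
\[\Lambda=\cO[[x_1,\dots,x_e]][[K_1\times K_2]].\]
Here $K_1\subset\GL_n(L)$ and $K_2\subset\SL_2(\Z_p)^{nm_1}$ are uniform open subgroups. The $x_i$ come from the diamond operators and from the centres of the blocks other than the first. The relative dimension of $\Lambda$ is $e+dn^2+3nm_1$. By (A), $C$ has perfect amplitude in degrees $\le0$ and $C^{\BM}$ in degrees $\ge0$. We put
\[H=H^0(C^{\BM}).\]
This is a torsion-free $\Lambda$-module, and $H^{j}(C^{\BM})=H^{j+1}(\partial)$ for $j\ge1$.

We recall the theory of $\GL_2(\Q_p)$ \cite[\S8]{Pas}, on the dual side and with varying central character. The block of $\bar t_i\oplus\bar r_i$ consists of two principal series, with projective envelopes $P_0,P_1$. Its centre is the pseudodeformation ring of $\bar t_i\oplus\bar r_i$. There are maps between $P_0$ and $P_1$ in both directions, whose composites are a generator $\xi$ of the reducibility ideal. For a module $X$, the cokernels of the two induced maps between $\Hom(P_0,X)$ and $\Hom(P_1,X)$ are the two components of the Borel-ordinary part of $X$. An admissible object killed by the maximal ideal of the centre has finite length.

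There are $nm_1$ factors $\GL_2(\Q_p)$. For $\delta\in\{0,1\}^{nm_1}$ we get an exact functor $\mathbb V_\delta=\Hom(\hat\bigotimes P_{\delta_i},-)$.

\subsection{Local-global compatibility}
\begin{lemma}\label{dense}
Fix $N$ and $u|p$. Take ordinary parts and types at $u$ only, for any parabolic, and complete at all other places above $p$. The resulting homology $\mathbf H$ is concentrated in degree $D$ and is $\cO$-flat. The eigenvectors in classical interior cohomology span a dense subspace of its dual.
\end{lemma}
\begin{proof}
The locally symmetric space of $\GL_{n/F}$ has dimension $n^2m-1$, and only the unipotent radical at $u$ contributes further homology. So the boundary homology vanishes in degrees $\ge n^2m+3n^2[F_u^+:\Q_p]$, and in particular in degrees $\ge D$. By (A), the homology is concentrated in degree $D$ and embeds in $H_D^{\BM}$. This is a submodule of a projective module over the Iwasawa algebra.

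Such a module embeds in the product of its specializations at locally algebraic representations which are dominant for $\mathsf G$; these may be taken algebraic on the factors $\GL_2(\Q_p)$. By the control theorem for ordinary parts, the image of $\mathbf H$ in each specialization lies in classical interior homology.
\end{proof}

\begin{proposition}\label{lgc}
The following hold for $\mathsf Q$. They also hold for smaller parabolics, for other residual central characters, and with further types imposed, with $\fX$ modified accordingly.
\begin{enumerate}[(i)]
\item The ring $\mathbb T$ acts through $R$ on the cohomology of $C$ and of $C^{\BM}$. At a point of the support, the determinant of $s|_{\Gal_u}$ is a product of determinants indexed by the blocks. Each factor has the dimension of its block, its top coefficient is the central character of the block, and it lies in $Z$ if a type is imposed.
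\item On $H^0(C)$ this factorization holds as an identity at $u\in S_1$, where the two-dimensional factors are given by the centres of the blocks of $\GL_2(\Q_p)$.
\item Over $\hat R$, the module $\mathbb V_\delta H^0(C)$ is supported on the image of $\fX_Z$. Over $X^\circ$ it is a module on $\fX^\circ/\mathbb G_m$, and the centres act through the graded pieces of the filtrations.
\item Over $X^\circ$, the action of $\Gamma^*$ comes from an action of the Azumaya algebra $\End(V)$.
\end{enumerate}
\end{proposition}
\begin{proof}
A classical interior eigenvector has an odd polarized Galois representation. If it is ordinary at $u$, this representation has a filtration at $u$ of the given shape. The graded pieces have the weights and types of the blocks, and their determinants are the central characters \cite[\S3.1]{CN}, \cite{Hev}. The centres of the blocks of $\GL_2(\Q_p)$ act through the two-dimensional pieces \cite[\S3.5]{Pan}, \cite{PT}.

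By Lemma \ref{dense}, an operator which kills all these eigenvectors kills $\mathbf H$. It then kills the cohomology of every complex obtained from $\mathbf H$ by derived functors commuting with it. If it does not depend on $N$, it kills the cohomology of $C$. For the centres of the blocks, the passage to the limit uses that representations of $\GL_2(\Q_p)$ of finite length are finitely presented. By Poincar\'e duality, relations among Hecke operators and central characters hold for $C^{\BM}$ as well.

To get operators independent of $N$, let $\Phi$ be the free profinite product of the groups $\Gal_u$, $u|p$, and of the free group on the marked generators. It surjects onto all $\Gamma_N$ and onto $\Gamma$. Let $R_\Phi$ be the deformation ring of the determinant for $\Phi$, completed tensored with the centres. Statement (ii) is a family of identities in $R_\Phi$. The condition in (i) defines a closed subset of $\Spec R_\Phi$, since multiplication of determinants is a finite map. This proves (i) and (ii).

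For (iii), use the functions on $\Spec R_\Phi[1/p]$ which vanish on the stack of polarized representations of $\Phi$ with a filtration at $u$, with or without the type conditions. The image of this stack is closed. A point lies in it only if its semisimple representation has such a filtration. Near an irreducible point with a unique and infinitesimally rigid filtration, the scheme-theoretic image is the coarse space. Intersecting over $u$ and restricting to $\Spec\hat R$ gives (iii).

For (iv), we first show that a big classical eigenspace $W$ is a sum of copies of $V$; compare \cite{BLR,Nek}. The relation (B) holds on the Zariski closure of the Galois group in $\GL(V)\times\GL(W)$. So the kernel of its projection to $\GL(V)$ is unipotent. Every constituent of $W$ has its weights among those of the minuscule representation $V$, and so is isomorphic to $V$. If the kernel were nontrivial, its Lie algebra would have a vector of weight zero, because its weights lie in the root lattice. Some element with distinct eigenvalues on $V$ would then act non-semisimply on $W$, contradicting (B).

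Now take a point of $X^\circ$, and finitely many elements of $\Gamma^*$ witnessing that it is big. Choose words $w_i$ in them which form a basis of $\End(V)$ at this point. Choose a polynomial $\Delta$ in traces which is nonzero at this point, and which vanishes when the tuple is not big or the $w_i$ are not a basis. For any $g$ there is a universal identity $\Delta^jV(g)=\sum f_iV(w_i)$, where the $f_i$ are polynomials in traces. The operator $\Delta(\Delta^jg-\sum f_iw_i)$ kills every classical eigenvector, big or not. These relations give (iv) on $\{\Delta\ne0\}$.
\end{proof}

\subsection{The boundary}
Let $\cM_r$ be the patched dual of $\tilde H(U')$, localized at $\bar r$ and its flags. Let $\cM_r(\sigma_v)$ be the module obtained from it by imposing the type $\sigma_v$. Let $\cD'\subset\cE$ be the closed set where $\det t=\det r$ on $\Gal_L$. It contains $\cD$.

\begin{proposition}\label{bdry}
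The cohomology of $\partial$ is supported on $\cE$, and the commutator subgroup of $\Gamma^*$ acts on it unipotently. For each $i$ there is an exact sequence whose middle term is $\bigoplus_\delta\mathbb V_\delta H^i(\partial)$ and whose outer terms are, in some order on each boundary component,
\[\mathbf A^i=\cM_r\,\hat\otimes\,\Theta^i_A,\qquad \mathbf B^i=\Theta^i_B\,\hat\otimes\,\cM_r(\sigma_v).\]
These have the following properties.
\begin{enumerate}[(i)]
\item The group $\GL_n(L)$ acts on the left factors, on $\cM_r$ up to a fixed twist. The modules $\Theta_A^i,\Theta_B^i$ are sums of patched ordinary homology groups of $\GL_{n/F}$, and do not depend on $r$. The first block has central character $\det r$ on the support of $\mathbf A^i$, and $\det t$ on that of $\mathbf B^i$.
\item Both $\mathbf A^i$ and $\mathbf B^i$ have depth $\ge2$ along $\cD'$.
\item The module $\Theta_A^i$ is finite over its Hecke algebra. For some $i$ with $2\le i<h-1$, its fibre at $t$ is nonzero.
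\end{enumerate}
\end{proposition}
\begin{proof}
The first sentence follows from (C) and from \cite{Sch15}, where the order of nilpotence is independent of the level.

Filter the parabolic induction in (C) by Bruhat cells. Let $N_0$ be a compact open subgroup of the unipotent radical of $\mathsf Q$. A class in the $N_0$-cohomology of sections over a closed union of cells extends to an $N_0$-stable open and closed neighbourhood, and hence to the whole flag variety. So the long exact sequences break into short ones; compare \cite[\S5.3]{ACC}.

By the geometric lemma \cite{Hey}, the cell of $w$ contributes the parabolic induction of a twist of a derived ordinary part of the cohomology of the Levi subgroup of $\mathsf P$. Its degree is shifted by the dimension $l$ of the intersection of the unipotent radicals of $\mathsf Q$ and $w\mathsf Pw^{-1}$. The same ordinary part occurs, without induction, in the boundary for a parabolic contained in $\mathsf Q$. So it satisfies Proposition \ref{lgc}(i).

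At $u\in S_0$ all constituents of $\bar s|_{\Gal_u}$ have dimension $n$. So $w$ permutes the three blocks. The residual central characters leave one permutation if $u\ne v$, and two if $u=v$. At $u\in S_1$, the constituents assigned to each factor $\GL_n$ must multiply to its central character. By the choice of $\psi_0$, they are exactly the constituents of $\bar t$, of $\bar r$ or of $\bar t'$. So after applying the $\mathbb V_\delta$ there is one cell at $u$. It is induced from a torus, and $\bigoplus_\delta\mathbb V_\delta$ returns the inducing module. The two cells at $v$ give $\mathbf A^i$ and $\mathbf B^i$ by the K\"unneth formula, as $\cM_r$ and $\cM_r(\sigma_v)$ are $\cO$-flat. This proves (i).

For (ii), let $z_1\in L^\times$ be a principal unit of infinite order and $z_2$ a uniformizer. Let $\alpha\in\cO$ lift the residual eigenvalue of $z_2$. The sequence $\varpi,z_1-1,z_2-\alpha$ is regular on $\cM_r$ and on $\cM_r(\sigma_v)$. For the first two elements this follows from projectivity. For the third, d\'evissage reduces us to the patched modules of Serre weights. These are maximal Cohen--Macaulay on components of special fibres of crystalline deformation rings, and such components are stable under unramified twists. By d\'evissage in the other tensor factor, the two elements $z_i\otimes1-1\otimes z_i$, normalized to act by $\det r(z_i)-\det t(z_i)$, form a regular sequence on $\mathbf A^i$ and on $\mathbf B^i$. They vanish on $\cD'$.

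For (iii), note that $\Theta_A^i$ is finite over a commutative Iwasawa algebra. By the choice of $\sigma_v$, the point $r'$ lies on a Hida family in which classical points are Zariski dense. Their base changes to $\GL_{n/F}$ are cuspidal. After twisting by $\psi$, they occur in homology with lowest degree $m\binom n2$ \cite[\S2.4]{ACC}. So they lie in the support of the ordinary homology in that degree. This support is closed, so it contains $t$.

A place $u\in S_1$ contributes $3\binom n2+2n$ to $l$ if it lies in one of the sets $S_1^\pm$, and $3\binom n2$ if it lies in the other. So the class occurs in degree
\[i=D-m\tbinom n2-l=nm_1+O(m_0),\]
whereas $h=2nm_1+nm_0$.
\end{proof}

\subsection{Depth estimates}
Let $X$ be a cohomology module of $C^{\BM}$, or a subquotient of a finite sum of these. Then the quotient of $X_{K_1}$ by the maximal ideal of $R$ has finite length over $\GL_2(\Q_p)^{nm_1}$. For $H^0(C)$ this follows from Proposition \ref{lgc}(ii). For the boundary it follows from the description of the cells above. The property passes to subquotients and extensions by the Artin--Rees lemma. In particular this quotient has dimension at most $nm_1$, and $\mathbb V_\delta X$ is finitely generated over $R[[K_1]]$.

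Let $\mathcal R$ be the $\fp$-adic completion of $R[[K_1]][1/p]$, a Noetherian $\hat R$-algebra. Let $\Psi_\delta X$ be the $\fp$-adic completion of $\mathbb V_\delta X[1/p]$. The functor $\Psi_\delta$ is exact. Put $H_\delta=\Psi_\delta H$.

\begin{proposition}\label{depth}
\begin{enumerate}[(i)]
\item $H_\delta$ has depth $\ge2$ along the complement of $X^\circ$ in its support.
\item $H^i_\cE(H_\delta)\cong\Psi_\delta H^i(\partial)$ for $2\le i<h-1$.
\item The commutator subgroup of $\Gamma^*$ acts unipotently on $H^i_\cE(H_\delta)$ for $i<h-1$, and on $H^i_\cD(H_\delta)$ for $i<h+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a closed set $Y\subset\Spec R$, let $g(Y)$ be the least codimension over $\Lambda$ of a module $X$ as above which is supported on $Y$. We use the dimension theory of \cite[Appendix A]{GN}. In particular, dividing by a central element lowers the dimension by at most $1$, and taking $K_1$-coinvariants lowers it by at most $dn^2$.

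We first show that $g(\cE)\ge h-1$. By Artin--Rees, the support of $(X/\varpi)_{K_1}$ lies in that of $C^{\BM}\lotimes_{K_1}\F$. There Proposition \ref{lgc}(i) applies with a type on the first block too, and the determinant of this block on inertia is fixed. So the first block lies in a set of dimension $\nu+1$. If $X$ is supported on $\cE$, then \eqref{dimE} with $j=0$ bounds its relative dimension by
\[(e+nm_1-nm+1)+nm_1+dn^2 .\]
Subtracting from $e+dn^2+3nm_1$ gives $g(\cE)\ge nm+nm_1-1=h-1$. On $\cD$ the second block equals the first, which removes $\nu+d+1$ further dimensions. So $g(\cD)\ge h+1$.

Let $Y$ be the union of $\cE$ and of those components through $\fp$ of the locus in the support of $H$ where the conditions defining $X^\circ$ fail. Outside $\cE$ we have $H=H^0(C)$. By Proposition \ref{lgc}(iii), Lemma \ref{codim} and \eqref{dimX}, these components have relative dimension at most $e-\nu+2nm_1$, unless they lie in $\cE$. (The finitely many other blocks of $\GL_2(\Q_p)$ with the same central characters are split off from all complexes, as there are no extensions between blocks.) The centre of $K_1$ acts through a finite $R$-algebra, so the closed fibre of $X$ has dimension at most $dn^2-d+nm_1$. Hence $g(Y)\ge\nu+d\ge2$.

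Now let $Y$ be any of these three sets. Lift generators of its ideal to a sequence $f$ in $\mathbb T$. The cohomological Koszul complex $K^\bullet(f^a)\otimes C^{\BM}$ has perfect amplitude in degrees $\ge0$, and its cohomology has codimension $\ge g(Y)$. Its lowest cohomology group, say in degree $i$, embeds in a module of projective dimension $\le i$. Since $\Lambda$ is Auslander regular, $i\ge g(Y)$.

Apply $\Psi_\delta$ to the hypercohomology spectral sequence and take the colimit over $a$. We get an equivariant spectral sequence with terms
\[H^i_Y(\Psi_\delta H^j(C^{\BM})),\]
whose abutment vanishes in degrees $<g(Y)$. This gives (i). It also shows that, for $i<g(Y)$, the group $H_Y^i(H_\delta)$ has a finite filtration by subquotients of terms with $j\ge1$. With Proposition \ref{bdry} this gives (iii). For $Y=\cE$, the terms with $j\ge1$ vanish unless $i=0$, which gives (ii).
\end{proof}

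\section{Locality of $\Pi(r)$}\label{sec:proof}
\subsection{The middle degree homology as a graded module}
Let $V=\bigoplus_{|j|\le nm}V_j$ be the weight decomposition of $V$ at the point $s$. The spaces $V_{\pm nm}$ are lines.

\begin{theorem}\label{graded}
There is a sheaf $\cW$ on $\fX$, with an action of $\GL_n(L)$, such that $M=\Gamma(\fX,\cW)$ satisfies
\[H_\delta\cong\bigoplus_jV_j\otimes_EM_{|\delta|-j}\qquad\text{for all }\delta .\]
It satisfies the hypotheses of Proposition \ref{swap} with $w_-=-nm$ and $w_+=nm+nm_1$.
\end{theorem}
\begin{proof}
Over $X^\circ$ we have $H=H^0(C)$. By Proposition \ref{lgc}(iii), (iv) and Morita equivalence, $H_\delta=V\otimes\cW_\delta$ there, for an equivariant sheaf $\cW_\delta$ on $\fX^\circ$.

Fix one factor $\GL_2(\Q_p)$, and let $\delta,\delta'$ differ only at this factor. We have maps $\phi:H_\delta\to H_{\delta'}$ and $\phi':H_{\delta'}\to H_\delta$ whose composites are $\xi$. The element $\xi$ is injective on $H$. Indeed, its kernel is built from parabolic inductions of admissible representations of the torus, so it is torsion over $\Lambda$.

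The corresponding two-dimensional graded piece deforms $t_i\oplus r_i$. Let $b_*$ and $c_*$ be its off-diagonal coordinates, of weights $1$ and $-1$. Then $\xi$ is $b_*c_*$ times a unit, and $b_*=0$ and $c_*=0$ are the loci where the two refinements of the filtration exist. The cokernels of $\phi$ and $\phi'$ are the ordinary parts for these two refinements. So, by Proposition \ref{lgc}(iii) for the smaller parabolic, we may order $\delta,\delta'$ so that locally on $X^\circ$
\[b_*H_{\delta'}\subset\phi H_\delta,\qquad c_*H_\delta\subset\phi'H_{\delta'} .\]
The second inclusion gives $c_*\phi H_\delta\subset b_*c_*H_{\delta'}$, and hence $\phi H_\delta=b_*H_{\delta'}$. Thus $b_*^{-1}\phi$ identifies $\cW_\delta$ with $\cW_{\delta'}$, up to a shift of weights by one. After labelling $P_0,P_1$ suitably at each factor, $\cW_\delta$ is $\cW_0$ shifted by $|\delta|$.

Let $\cW$ be the direct image of $\cW_0$ on $\fX$. The displayed formula follows from Proposition \ref{depth}(i). In particular $M_w$ is finitely generated over $\mathcal R$ for $w_-\le w\le w_+$. By Proposition \ref{model},
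\[w_+-w_-=2nm+nm_1=\beta+\gamma .\]

Let $w_-<w<w_+$, and write $w=|\delta|-j$ with $|j|<nm$. The space $V_j$ is a sum of tensor products of exterior powers of conjugates of $t,r,t'$. Since $|j|<nm$, one of these products contains an exterior power $\wedge^a$ with $0<a<n$. So some $g$ in the commutator subgroup has an eigenvalue $\alpha\ne1$ on $V_j$.

The projector onto the corresponding generalized eigenspace of the universal $V(g)$ is a polynomial in $g$ over $\hat R$. Its image on $H_\delta$ has $M_w$ as a direct summand. It kills every module on which $g$ is unipotent. By Proposition \ref{depth}(iii), $M_w$ has depth $\ge h-1$ along $\cE$ and depth $\ge h+1$ along $\cD$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathbf A$ and $\mathbf B$ be the $\fp$-adic completions of the sums of the $\mathbf A^i[1/p]$ and of the $\mathbf B^i[1/p]$ over $2\le i<h-1$. Let $W_1,W_2$ be given by Proposition \ref{swap}. By Proposition \ref{depth}(ii) and Theorem \ref{graded},
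\[\bigoplus_\delta\bigoplus_{2\le i<h-1}\Psi_\delta H^i(\partial)\cong\bigoplus_{i<h-1}H^i_\cE(M_{w_-}\oplus M_{w_+}).\]
Away from $\cD$ the right side is $W_1^{\oplus2}\oplus W_2^{\oplus2}$. The left side has depth $\ge2$ along $\cD'$ by Proposition \ref{bdry}(ii). As $W_1$ and $W_2$ have depth $\ge2$ along $\cD$, they have depth $\ge2$ along all of $\cD'$.

Away from $\cD'$, the central character of the first block separates $\mathbf A$ from $\mathbf B$, and $W_2$ from $W_1$. Therefore
\[\mathbf A\cong W_2^{\oplus2},\qquad\mathbf B\cong W_1^{\oplus2}.\]
Proposition \ref{swap}(ii) now gives
\begin{equation}\label{AB}
\mathbf A/\fp\mathbf A\cong\mathbf B/\fp\mathbf B .
\end{equation}
By functoriality, this isomorphism is $\mathcal R$-linear and $\GL_n(L)$-equivariant.

We compute the two sides. Call $g\in\Gamma$ \emph{separating} if, at the point $s$, the characteristic polynomials of $t(g),r(g),t'(g)$ are pairwise coprime, and the same holds with $r'$ in place of $r$. For any $g$ in the index two subgroup, some $g\tau^j$ is separating. Moreover $\tau$ acts by the constant scalars $\zeta,1,\zeta^{-1}$ on $\Spec A$, since the primes above $q_0$ where $\psi_0$ ramifies are good. So the Hecke operators at separating Frobenius elements generate the maximal ideal of $A$.

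By Hensel's lemma, these operators generate on $\mathbf A$ and $\mathbf B$ the same ideal as the corresponding Hecke operators of $\GL_{n/F}$ and of $\mathsf G_0$. So each side of \eqref{AB} is the tensor product of the fibres of its two factors. The fibre of $\cM_r$ is dual to the eigenspace $\Pi(r,U')$ of level $U'$. The fibres of $\cM_r(\sigma_v)$ and of $\bigoplus\Theta_A^i$ are finite-dimensional, and the latter is nonzero by Proposition \ref{bdry}(iii). Let $\Theta$ be the dual of the fibre of $\bigoplus\Theta_B^i$, with the fixed twist removed. Then \eqref{AB} becomes
\[\Pi(r,U')^{\oplus a}\cong\Theta^{\oplus b(r)},\qquad a\ge1 .\]
Here $b(r)\ge1$, because $\Pi(r)\ne0$.

The representation $\Theta$ depends only on $t$ and on the auxiliary data. These were chosen to work for the pair $(r',r')$ too. Hence $\Pi(r',U')^{\oplus a}\cong\Theta^{\oplus b(r')}$, and
\[\Pi(r,U')^{\oplus ab(r')}\cong\Pi(r',U')^{\oplus ab(r)}.\]

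It remains to return to the level $U$. Let $q\in S'\setminus S$. By density of classical points, the Bernstein centre of $\GL_n(F_q^+)$ acts on the eigenspace of $r$ through the character attached to the unramified representation $r|_{\Gal_q}$. Since $q$ is good, the corresponding principal series is irreducible, and the fibre of the Iwahori--Hecke algebra at this character is a matrix algebra. So, as the level at $q$ shrinks, the eigenspace is this principal series tensored with a multiplicity space. Therefore $\Pi(r,U')$ is a finite sum of copies of $\Pi(r)$, and likewise for $r'$. This proves the theorem. \qed

\end{document}
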